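\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbb M}
\newcommand{\G}{\mathbb G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Fix}{Fix}

\title{Optimal quantum expanders and \\ the free orthogonal quantum group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

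\begin{abstract}
Brannan, Culf and Vernooij obtained quantum expanders of bounded degree (Kraus rank) from discrete quantum groups with property (T). We determine the best asymptotic spectral gap of a quantum expander of any given degree $d\geq 3$. The least second singular value of a bistochastic channel of degree $d$ on $n\times n$ matrices converges to $2/\sqrt{d+2}$ as $n\to\infty$. This is strictly smaller than the Ramanujan value $2\sqrt{d-1}/d$. The channels that attain it are not mixed unitary: they are matrix models of the free sphere, a homogeneous space of the quantum group $O_d^+$. We also remove the dependence on the size of the Kazhdan set from the expansion bound in the property (T) construction.
\end{abstract}

\section{Introduction}

A quantum expander family is a sequence of bistochastic channels on matrix algebras of growing size, with bounded degree and a uniform spectral gap (cf.\ Section \ref{subsec:expanders}). The degree of a channel $\Phi$ is its Kraus rank. Its quality is measured by the second singular value $\lambda(\Phi)$, by the second eigenvalue $\lambda_2(\Phi)$, or by the edge expansion $h_Q(\Phi)$.

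Most known quantum expanders are averages of unitary conjugations. Brannan, Culf and Vernooij \cite{BCV25} proposed quantum groups as a source of other examples. Their main result, \cite[Theorem A]{BCV25}, starts from a property (T) discrete quantum group with symmetric Kazhdan pair $(E,\epsilon)$ and irreducible representations of dimensions $n_i\to\infty$. It produces channels of bounded degree on $\M_{n_i}$ with
\begin{equation}\label{eq:BCV}
h_Q\geq\frac{\epsilon^2}{4\sum_{x\in E}\dim x}.
\end{equation}
The channels which they compute from bicrossed products and tracial states turn out to be mixed unitary. This leaves open whether quantum groups can give better expanders than groups do.

The benchmark is the Ramanujan value $2\sqrt{d-1}/d$. An average of $d$ unitary conjugations cannot asymptotically have a smaller second singular value \cite{Pis97,Has07,Tim24}, and Hastings \cite{Has07} showed that random unitaries attain it. For suitable $d$ it is also attained explicitly, through Harrow's transfer from Cayley graphs \cite{Har08}, and efficient implementations were recently found by Iyer, Jain, Jordan and Somma \cite{IJJS26} and by Jain \cite{Jai26}. For general Kraus operators, the optimal order $d^{-1/2}$ is known \cite{GJN18,LY23,Tim24}. Timhadjelt \cite{Tim24} remarks that the sharp unitary lower bound does not extend directly to general channels. We show that it fails for them in every degree $d\geq3$, and we find the correct constant (see Theorems \ref{thm:lower} and \ref{thm:upper}).

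\begin{theoremA}
Let $d\geq3$.
\begin{enumerate}
\item[(i)] For every sufficiently large $n$ there is an undirected bistochastic channel $\Phi_n$ on $\M_n$ of degree $d$, such that
\[
\lim_{n\to\infty}\lambda(\Phi_n)=\frac{2}{\sqrt{d+2}}<\frac{2\sqrt{d-1}}{d}
\qquad\text{and}\qquad
\liminf_{n\to\infty}h_Q(\Phi_n)\geq\frac12-\frac1{\sqrt{d+2}}.
\]
Each $\Phi_n$ is an extreme point of the set of channels, and is not mixed unitary.
\item[(ii)] Every sequence of bistochastic channels of degree at most $d$, in dimensions tending to infinity, satisfies $\liminf\lambda\geq2/\sqrt{d+2}$. For undirected channels the same holds for $\lambda_2$.
\end{enumerate}
\end{theoremA}

Thus the conclusion of \cite[Theorem A]{BCV25} holds for arbitrary dimensions $n_i\to\infty$, in every degree $d\geq3$, and with the largest asymptotic spectral gap that this degree allows. For $d=3$ the gap is $0.105\ldots$, against the Ramanujan gap $0.057\ldots$. The number $2/\sqrt{d+2}$ is the norm of a standard generator of the free orthogonal quantum group $O_d^+$, computed by Banica, Collins and Zinn-Justin \cite{BCZ09}.

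The channels in Theorem A are random, and they come from a homogeneous space of $O_d^+$ rather than from property (T). Under the original hypotheses, and within the original class of channels, the bound \eqref{eq:BCV} can be improved as follows (see Theorem \ref{thm:T}).

\begin{theoremB}
Let $\hat\G$ be an infinite property (T) discrete quantum group with symmetric Kazhdan pair $(E,\epsilon)$. There is a symmetric state $\psi$ supported on $E$ such that, for every irreducible unitary representation $U$ of finite dimension at least two, the channel $Y\mapsto(\psi\otimes\id)(U(1\otimes Y)U^*)$ has $\lambda_2\leq1-\epsilon^2/2$ and $h_Q\geq\epsilon^2/4$.
\end{theoremB}

Most of the work goes into Theorem A(i). The coordinates $x_i$ of the free sphere of Banica and Goswami \cite{BG10} define an infinite-dimensional channel $y\mapsto\sum_ix_iyx_i$, and we first show that it has the required gap. We then realise the $x_i$ as continuous functions of free semicircular variables, substitute Gaussian matrices, and correct the result to an exactly bistochastic map. The substitution requires a norm bound for polynomials in left and right multiplications by the \emph{same} Gaussian matrices (Theorem \ref{thm:two-sided}). This extends the upper bound of Haagerup and Thorbj{\o}rnsen \cite{HT05}. The closest related results concern conjugation by Haar unitaries \cite{BoC24}. A random matrix analogue of the Akemann--Ostrand property is conjectured in \cite{HJK26}, and Theorem \ref{thm:two-sided} is a Gaussian statement of this kind.

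Section \ref{sec:background} collects the results that we quote. Section \ref{sec:lower} proves the lower bound. Section \ref{sec:gap} treats the spectral gap of the free sphere, Section \ref{sec:semicircular} constructs its semicircular models, and Section \ref{sec:matrices} completes the proof of Theorem A. Section \ref{sec:T} proves Theorem B and can be read independently. Some open questions are listed in Section \ref{sec:discussion}.

\section{Background}\label{sec:background}

Tensor products of C*-algebras are minimal, free products are reduced, and $\tau$ denotes a faithful tracial state. A \emph{tuple} is a $d$-tuple $z=(z_1,\dots,z_d)$ of self-adjoint operators. For $I\in[d]^n$ and $\xi\in(\C^d)^{\otimes n}$ we write
\[
z_I=z_{i_1}\cdots z_{i_n},\qquad z(\xi)=\sum_I\xi(I)z_I,\qquad\Phi_z(y)=\sum_iz_iyz_i.
\]
Throughout, $d\geq3$ is fixed, $q\in(0,1)$ is defined by $q+q^{-1}=d$, and
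\[
Q=-q,\qquad\omega=\frac2{\sqrt{d+2}}=\frac{2\sqrt q}{1+q}.
\]
Note that $q<0.382$ and $\omega<0.9$.

\subsection{Quantum expanders}\label{subsec:expanders}

We use the terminology of \cite{BCV25}. A map $\Phi(Y)=\sum_iK_iYK_i^*$ on $\M_n$ is \emph{bistochastic} if $\sum_iK_i^*K_i=\sum_iK_iK_i^*=1$. Its \emph{degree} is the least possible number of the $K_i$. We regard $\Phi$ as an operator on $\M_n$ with the Hilbert--Schmidt inner product, and call it \emph{undirected} if it is self-adjoint. Put $\tr=n^{-1}\Tr$, $\Pi(Y)=\tr(Y)1$ and
\[
\lambda(\Phi)=\|\Phi-\Pi\|,\qquad h_Q(\Phi)=\min_{p}\frac{\Tr((1-p)\Phi(p))}{\min\{\Tr p,\Tr(1-p)\}},
\]
where $p\neq0,1$ runs over projections. If $\Phi$ is undirected, $\lambda_2(\Phi)$ is its largest eigenvalue on the traceless matrices. The quantum Cheeger inequality \cite{Has07} then gives
\begin{equation}\label{eq:cheeger}
h_Q(\Phi)\geq\tfrac12(1-\lambda_2(\Phi))\geq\tfrac12(1-\lambda(\Phi)).
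\end{equation}

\subsection{The free orthogonal quantum group}

Let $C(O_d^+)$ be the reduced C*-algebra of Wang's free orthogonal quantum group \cite{Wan95}. It is generated by the self-adjoint entries of an orthogonal matrix $(u_{ij})$, and its Haar state $h$ is a faithful trace. Write $u_{IJ}=u_{i_1j_1}\cdots u_{i_nj_n}$. For a noncrossing pairing $\pi$ of $n$ points, let $\xi_\pi\in(\C^d)^{\otimes n}$ be the indicator function of the words that are constant on each pair. Let $\Fix_n$ be the span of these vectors, so that $\Fix_n=0$ for odd $n$.

\begin{theorem}\label{thm:On}
\begin{enumerate}
\item[(a)] \textup{\cite{Ban96,BC07}} The matrix $(h(u_{IJ}))_{I,J\in[d]^n}$ is the orthogonal projection onto $\Fix_n$.
\item[(b)] \textup{\cite{BCZ09}} The law of $u_{11}$ with respect to $h$ has support $[-\omega,\omega]$.
\item[(c)] \textup{\cite{Ver07}} There are $C,p$ such that $\|y\|\leq C(1+n)^p\|y\|_2$ for all polynomials $y$ of degree at most $n$ in the $u_{ij}$.
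\end{enumerate}
\end{theorem}

Let $v_n$ be the projection of $e_1^{\otimes n}$ onto $\Fix_n$. It is the only vector of $\Fix_n$ with $\langle\xi_\pi,v_n\rangle=1$ for all $\pi$. By (a),
\begin{equation}\label{eq:vn}
v_n(I)=h(u_{i_11}\cdots u_{i_n1}),\qquad\|v_n\|^2=h(u_{11}^n).
\end{equation}

The irreducible representations of $O_d^+$ act on the spaces $H_k\subset(\C^d)^{\otimes k}$ of tensors annihilated by every contraction of two adjacent indices \cite{Ban96}. The dimensions $D_k=\dim H_k$ satisfy $D_{k+1}=dD_k-D_{k-1}$, with $D_{-1}=0$ and $D_0=1$. Hence $D_k^2-D_{k-1}D_{k+1}=1$ and
\[
D_k=q^{-k}\frac{1-q^{2k+2}}{1-q^2},\qquad q_k:=\frac{D_{k-1}}{D_k}<q.
\]
Let $P_k$ be the projection onto $H_k$. Define operators on $\bigoplus_kH_k$ by $T_i\xi=P_{k+1}(e_i\otimes\xi)$ and $T_i'\xi=P_{k+1}(\xi\otimes e_i)$ for $\xi\in H_k$. Then $T_iT_j'=T_j'T_i$ and $\sum_iT_iT_i=0$, and $\sum_iT_iT_i^*=1$ on $H_k$ for $k\geq1$. Wenzl's recursion for $P_{k+1}$ \cite{Wen87} says that
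\begin{equation}\label{eq:wenzl}
T_i^*T_j=\delta_{ij}-q_kT_iT_j^*\quad\text{on }H_k,\qquad\text{so that}\qquad\sum_iT_i^*T_i=q_{k+1}^{-1}\quad\text{on }H_k.
\end{equation}
See \cite{HN24} for this formulation. Reversal of words exchanges $T_i$ and $T_i'$, so each such identity has a mirror image.

By the Peter--Weyl theorem, $\xi\otimes\zeta\mapsto\sqrt{D_k}\sum_{I,J}\xi(I)\zeta(J)u_{IJ}$ identifies $\bigoplus_kH_k\otimes H_k$ with $L^2(O_d^+)$. Left multiplication by $u_{ij}$ becomes $u_{ij}^++(u_{ij}^+)^*$, where
\begin{equation}\label{eq:PW}
u_{ij}^+=\sqrt{q_{k+1}}\;T_i\otimes T_j\quad\text{on }H_k\otimes H_k.
\end{equation}

\subsection{Semicircular systems}

Let $\cF$ be the full Fock space of $\C^N$, with vacuum $\Omega$ and left and right creation operators $\ell_i,r_i$. The free semicircular variables $s_i=\ell_i+\ell_i^*$ generate a unital C*-algebra $\cS_N$ on which the vacuum state is a faithful trace. On $L^2(\cS_N)=\cF$, right multiplication by $s_i$ is $r_i+r_i^*$. For $w\in(\C^N)^{\otimes n}$, let $W(w)\in\cS_N$ be the element with $W(w)\Omega=w$. Bo\.zejko's Haagerup inequality (see \cite{BS98}) states that
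\begin{equation}\label{eq:bozejko}
\|W(w)\|\leq(n+1)\|w\|.
\end{equation}

For any $(A,\tau)$ there is a similar model \cite{Shl99}:
\begin{equation}\label{eq:fock}
L^2(A*\cS_d)=\bigoplus_{m\geq0}L^2(A)\otimes(\C^d\otimes L^2(A))^{\otimes m}.
\end{equation}
Here $A$ acts on the left and right through the outer legs, $s_i=\ell_i+\ell_i^*$, and $\ell_i^*b\ell_j=\delta_{ij}\tau(b)$ for $b\in A$. The vector $b_0\otimes e_{i_1}\otimes b_1\otimes\dots\otimes e_{i_m}\otimes b_m$ corresponds to the \emph{Wick word} of length $m$
\begin{equation}\label{eq:wick}
\sum_{j=0}^mb_0\ell_{i_1}b_1\cdots\ell_{i_j}b_j\ell_{i_{j+1}}^*b_{j+1}\cdots\ell_{i_m}^*b_m\in A*\cS_d.
\end{equation}

\subsection{The free sphere}

\begin{definition}
A tuple $x$ in $(A,\tau)$ is a \emph{Haar tuple} if $\tau(x_I)=v_n(I)$ for all $n$ and all $I\in[d]^n$.
\end{definition}

By \eqref{eq:vn} and faithfulness, every Haar tuple generates a copy of the same tracial C*-algebra $B=C^*(u_{11},\dots,u_{d1})$, the reduced algebra of the free sphere \cite{BG10}. In particular $\sum_ix_i^2=1$. The element $\Xi=\sum_ix_i\otimes x_i^{\op}$ of $B\otimes B^{\op}$ has moments $\|v_n\|^2$, so it has the same law as $u_{11}$. Therefore
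\begin{equation}\label{eq:coarse}
\|\Xi\|=\omega,\qquad\text{and}\qquad\|\Phi_x\|=\omega\ \text{ on }L^2(A*\cS_d)\ominus L^2(A).
\end{equation}
The second statement follows from the first and \eqref{eq:fock}.

Haar tuples can be recognised by their symmetry, as in \cite{Cur10}. Suppose that $A$ is generated by a family of tuples whose mixed moment vectors $(\tau(z^1_{i_1}\cdots z^n_{i_n}))_I$ all lie in $\Fix_n$. The substitution $z_i\mapsto\sum_jz_j\otimes u_{ji}$ preserves these moments. It therefore extends to a $*$-homomorphism $\alpha:A\to A\otimes C(O_d^+)$ with $(\tau\otimes\id)\alpha=\tau(\cdot)1$. This applies to $\cS_d$ and to $B$. It also applies to $B*\cS_d$, whose mixed moments are sums, over noncrossing pairings of the semicircular letters, of nested moments of $x$.

Call a tuple $z$ in such an algebra \emph{covariant} if $\alpha(z_i)=\sum_jz_j\otimes u_{ji}$, and an element $a$ \emph{invariant} if $\alpha(a)=a\otimes1$. If $z$ is covariant and $a=a^*$ is invariant, then $(az_ia)_i$ is covariant, $\Phi_z(a)$ is invariant, and $(\tau(az_I))_I\in\Fix_n$. Mixed moment vectors of covariant tuples also lie in $\Fix_n$. This has two consequences.
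\begin{enumerate}
\item[(C1)] A covariant tuple with $\sum_iz_i^2=1$ is a Haar tuple. Indeed, its moment vector has inner product $1$ with every $\xi_\pi$.
\item[(C2)] Let $z,z'$ be covariant, $\zeta\in H_l$ and $\xi\in H_k$. Then $\tau(z(\zeta)^*z'(\xi))$ vanishes if $k\neq l$, and equals $\langle\zeta,\xi\rangle$ times a constant depending only on $k,z,z'$ if $k=l$. Indeed, every noncrossing pairing that is not fully nested between the two groups contracts two adjacent indices of $\zeta$ or of $\xi$.
\end{enumerate}

\begin{lemma}\label{lem:sphere}
The maps $\xi\mapsto x(\xi)$, rescaled on each $H_k$, identify $\bigoplus_kH_k$ with $L^2(B)$. On $H_k$, left multiplication by $x_i$ is $c_kT_i+c_{k-1}T_i^*$ and right multiplication is $c_kT_i'+c_{k-1}T_i'^*$, where
\begin{equation}\label{eq:ck}
c_k^2=\frac q{1+q}\cdot\frac{1-Q^{k+1}}{1+Q^{k+2}},\qquad\frac{c_k^2}{q_{k+1}}=1-c_{k-1}^2=\frac1{1+q}\cdot\frac{1-Q^{k+2}}{1+Q^{k+1}}.
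\end{equation}
\end{lemma}

\begin{proof}
Since $\sum_ix_i^2=1$, the polynomial $x(\xi)-x(P_k\xi)$ has degree at most $k-2$. So the spaces $x(H_k)$ span the polynomials, and they are orthogonal by (C2). By Peter--Weyl, $\|x(\xi)\|_2=n_k\|\xi\|$ on $H_k$, with $n_k=D_k^{-1/2}\|P_ke_1^{\otimes k}\|$. This is positive because $T_1^*T_1\geq1-q$. Multiplication by $x_i$ is self-adjoint, reverses parity and raises degrees by at most one. It therefore has the stated form, with $c_k=n_{k+1}/n_k$. The relation $\sum_ix_i^2=1$ becomes $c_k^2/q_{k+1}+c_{k-1}^2=1$, with $c_{-1}=0$, and \eqref{eq:ck} solves this recursion.
\end{proof}

\section{An Alon--Boppana bound for bistochastic channels}\label{sec:lower}

The usual trace argument counts the words that reduce to the identity. For general Kraus operators we replace this count by an orthogonal projection onto $\Fix_{2m}$.

\begin{lemma}\label{lem:moments}
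If $\Phi$ is a bistochastic map on $\M_n$ of degree at most $d$, then $\Tr((\Phi^*\Phi)^m)\geq n^2h(u_{11}^{2m})$ for every $m$.
\end{lemma}

\begin{proof}
Choose Kraus operators $K_1,\dots,K_d$, and put $w(I)=\tr(K_{i_1}^*K_{i_2}\cdots K_{i_{2m-1}}^*K_{i_{2m}})$. Since $\Phi$ is unitarily equivalent to $\sum_iK_i\otimes\overline{K_i}$, we have $\Tr((\Phi^*\Phi)^m)=n^2\|w\|^2$. A noncrossing pairing contains a pair of neighbours. Summing over its index gives $\sum_iK_i^*K_i=1$ or $\sum_iK_iK_i^*=1$, and leaves a shorter alternating word. By induction, $\langle\xi_\pi,w\rangle=1$ for every $\pi$. Hence the projection of $w$ onto $\Fix_{2m}$ is $v_{2m}$, and \eqref{eq:vn} applies.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $\Phi_i$ be bistochastic maps on $\M_{n_i}$ of degree at most $d$, with $n_i\to\infty$. Then $\liminf_i\lambda(\Phi_i)\geq\omega$. If the $\Phi_i$ are undirected, then $\liminf_i\lambda_2(\Phi_i)\geq\omega$.
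\end{theorem}

\begin{proof}
Lemma \ref{lem:moments} gives $\lambda(\Phi_i)^{2m}\geq h(u_{11}^{2m})-n_i^{-2}$. Let $i\to\infty$ and then $m\to\infty$, and use Theorem \ref{thm:On}(b).

In the undirected case, suppose that along a subsequence $\lambda_2(\Phi_i)\to a<\omega$ and the empirical eigenvalue distributions converge to $\sigma$. Then $\sigma$ is supported in $[-1,a]$. By Lemma \ref{lem:moments} its support contains a point of modulus at least $\omega$, which must be negative. So the large odd moments of $\sigma$ are negative. This is impossible, since $\Tr(\Phi^m)=\sum_{I}|\Tr(K_{i_1}\cdots K_{i_m})|^2\geq0$ for every channel $\Phi$.
\end{proof}

\section{Spectral gap for the free sphere}\label{sec:gap}

We now study $\Phi_x$ on $L^2(B)\ominus\C1=\bigoplus_{k\geq1}H_k$, a space to which \eqref{eq:coarse} does not apply. Put
\[
R=\sum_iT_i'T_i^*,\qquad J=\sum_iT_iT_i',\qquad\kappa_k=\frac{(-1)^k}{D_k}.
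\]
On $H_k$, the operator $R$ is the compression of a cyclic rotation, so $\|R\|\leq1$. Decomposing by rotation eigenvalues is familiar from annular Temperley--Lieb theory \cite{JR06}. We derive the identities that we need directly.

\begin{lemma}\label{lem:mixed}
For $k\geq1$ we have $T_i^*T_j'=T_j'T_i^*+\kappa_kT_iT_j'^*$ on $H_k$.
\end{lemma}

\begin{proof}
The vectors $T_l\xi$ with $\xi\in H_{k-1}$ span $H_k$. By \eqref{eq:wenzl},
\[
(T_i^*T_j'-T_j'T_i^*)T_l\xi=T_i\big(q_{k-1}T_j'T_l^*-q_kT_l^*T_j'\big)\xi.
\]
We must show that the bracket equals $\kappa_kT_j'^*T_l$ on $H_{k-1}$. For $k=1$, both are $-\delta_{jl}/d$. For $k\geq2$, use the induction hypothesis together with $-q_k\kappa_{k-1}=\kappa_k$ and $q_{k-1}-q_k=\kappa_k\kappa_{k-1}$. The bracket becomes $\kappa_k(T_lT_j'^*+\kappa_{k-1}T_j'T_l^*)$. This is $\kappa_kT_j'^*T_l$, by the adjoint of the induction hypothesis.
\end{proof}

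For $k\geq1$ and $r\in[-1,1]$, let $H_{k,r}$ be the $r$-eigenspace of $\re R$ in $H_k$. Define
\[
\theta_k=q_{k+1}(1+\kappa_k)=q\,\frac{1+Q^k}{1+Q^{k+2}},\qquad r^+=-\theta_kr,\qquad g_k=\frac{(1-Q^{k+2})^2}{(1+Q^{k+1})(1+Q^{k+3})}.
\]
Note that $0<\theta_k\leq q(1+q^2)<\frac12$.

\begin{lemma}\label{lem:jacobi}
On $\bigoplus_{k\geq1}H_k$ we have $\frac2\omega\Phi_x=\Delta+\tilde J+\tilde J^*$, where $\Delta$ acts on $H_{k,r}$ as the scalar $\omega(r-r^+)$, and $\tilde J$ maps $H_{k,r}$ into $H_{k+2,r^+}$ with squared norm at most $g_k(1-(r^+)^2)$.
\end{lemma}

\begin{proof}
Put $S=\sum_iT_i^*T_i'$. By Lemma \ref{lem:mixed}, $S=R+\kappa_kR^*$ on $H_k$. From \eqref{eq:ck} and the identity $1\pm\kappa_k=(1\pm Q^k)(1\mp Q^{k+2})/(1-Q^{2k+2})$ one obtains
\[
c_{k-1}^2=(1-\kappa_k)c_k^2,\qquad c_k^2=\frac{\omega^2}4(1+\theta_k),\qquad\frac{c_k^2c_{k+1}^2}{q_{k+1}}=\frac{\omega^2}4g_k.
\]
By Lemma \ref{lem:sphere}, the degree-preserving part of $\Phi_x$ on $H_k$ is $c_k^2S+c_{k-1}^2R^*=2c_k^2\re R$. This gives $\Delta$. The degree-raising part is $c_kc_{k+1}J$. Applying \eqref{eq:wenzl} on $H_{k+1}$, we find that on $H_k$
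\[
RJ=\sum_{i,j}T_i'T_i^*T_jT_j'=-q_{k+1}JS,\qquad J^*J=\sum_{i,j}T_i'^*T_i^*T_jT_j'=q_{k+1}^{-1}-q_{k+1}S^*S.
\]
The mirror image of the first identity is $R^*J=-q_{k+1}JS^*$. Hence $(\re R)J=-\theta_kJ\re R$, and $JH_{k,r}\subset H_{k+2,r^+}$. For a unit vector $\xi\in H_{k,r}$ we have $\|S\xi\|\geq|\re\langle\xi,S\xi\rangle|=(1+\kappa_k)|r|$. The second identity then gives $\|J\xi\|^2\leq q_{k+1}^{-1}(1-(r^+)^2)$, as required.
\end{proof}

\begin{theorem}\label{thm:gap}
The norm of $\Phi_x$ on $L^2(B)\ominus\C1$ is at most $\omega$.
\end{theorem}

\begin{proof}
Let $\delta_k=0$ for odd $k$, and $\delta_k=\frac23q^k<0.1$ for even $k\geq2$. We have
\[
g_k-1=\frac{(-1)^kq^{k+1}(1-q)^2}{(1+Q^{k+1})(1+Q^{k+3})}\leq\frac{\delta_k}4.
\]
For odd $k$ the left side is negative. For even $k$, use that $q(1-q)^2\leq\frac4{27}$ and that the denominator is at least $(1-q^3)(1-q^5)>\frac89$.

Fix a sign $\varsigma$, and set
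\[
\alpha_{k,r}=1+\varsigma\omega r^++\delta_k,\qquad\beta_{k,r}=1-\varsigma\omega r-\delta_k.
\]
Both are positive, as $\omega<0.9$. Put $y=\varsigma\omega r^+$, so that $|y|\leq|r^+|\leq\frac12$. Since $\delta_{k+2}\leq0.15\,\delta_k$,
\begin{align*}
\alpha_{k,r}\beta_{k+2,r^+}&=1-y^2+\delta_k(1-y)-\delta_{k+2}(1+y+\delta_k)\\
&\geq1-(r^+)^2+\delta_k(0.5-0.15\cdot1.6)\geq g_k(1-(r^+)^2).
\end{align*}
Let $\xi=\sum\xi_{k,r}$ be a finite sum with $\xi_{k,r}\in H_{k,r}$. By Lemma \ref{lem:jacobi},
\[
2|\langle\xi_{k+2,r^+},\tilde J\xi_{k,r}\rangle|\leq\alpha_{k,r}\|\xi_{k,r}\|^2+\beta_{k+2,r^+}\|\xi_{k+2,r^+}\|^2.
\]
The map $(k,r)\mapsto(k+2,r^+)$ is injective, so summing gives
\[
\frac{2\varsigma}\omega\langle\xi,\Phi_x\xi\rangle\leq\sum_{k,r}\big(\varsigma\omega(r-r^+)+\alpha_{k,r}+\beta_{k,r}\big)\|\xi_{k,r}\|^2=2\|\xi\|^2.\qedhere
\]
\end{proof}

\section{Free spheres from semicircular systems}\label{sec:semicircular}

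For a Haar tuple $x$ in $\cS_N$, let $\Lambda(x)\leq1$ be the norm of $\Phi_x$ on $L^2(\cS_N)\ominus\C1$. We first show that such tuples exist, and then deform them to make $\Lambda(x)$ at most $\omega+\epsilon$.

\subsection{Scaling a semicircular system}

We look for a Haar tuple of the form $b^{1/2}s_ib^{1/2}$. This is an operator scaling problem in the sense of Gurvits \cite{Gur04}. We approach it through the Dyson equation for operator-valued semicircular elements \cite{HRS07}. For matrix coefficients, the link between the two appears in \cite{MS24}. The next lemma supplies the compactness needed in infinite dimensions.

\begin{lemma}\label{lem:contraction}
Let $\rho=2\sqrt{q(1-q)}<1$. Let $z$ be a tuple with $\sum_iz_i^2\leq1$, and let $\phi$ be a state such that $w=(\phi(z_I))_I$ lies in $\Fix_n$. Then $\|w\|^2\leq\rho^n$.
\end{lemma}

\begin{proof}
Let $\bar z$ and $\bar\phi$ be the corresponding tuple and state on the conjugate C*-algebra, and put $X=\sum_{i,j}z_i\otimes u_{ij}\otimes\bar z_j$. By Theorem \ref{thm:On}(a), $\|w\|^2=(\phi\otimes h\otimes\bar\phi)(X^n)$. It suffices to show that $\|X\|\leq\rho$.

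Represent $z$ on $\mathcal H$. The operators $L=\sum_iz_i\otimes T_i$ and $M=\sum_jT_j\otimes\bar z_j$ act on different legs of $(\mathcal H\otimes\bigoplus_kH_k)\otimes(\bigoplus_kH_k\otimes\bar{\mathcal H})$. By \eqref{eq:wenzl}, $L^*L+q_kLL^*=\sum_iz_i^2\otimes1\leq1$ in degree $k$. In particular $\|L\|\leq1$. With $c=\sqrt{q/(1-q)}<1$ we get, in degree $k$,
\begin{equation}\label{eq:LL}
cL^*L+c^{-1}q_kLL^*\leq c+(c^{-1}-c)q=\rho.
\end{equation}
The same holds for $M$. For $\xi=\sum_k\xi_k$ with $\xi_k\in\mathcal H\otimes H_k\otimes H_k\otimes\bar{\mathcal H}$, formula \eqref{eq:PW} gives
\[
|\langle\xi,X\xi\rangle|\leq\sum_k2\sqrt{q_{k+1}}\,|\langle M^*\xi_{k+1},L\xi_k\rangle|\leq\sum_k\big(c\|L\xi_k\|^2+c^{-1}q_k\|M^*\xi_k\|^2\big).
\]
Average this with the same bound with $L$ and $M$ exchanged, and apply \eqref{eq:LL}.
\end{proof}

\begin{proposition}\label{prop:scaling}
The algebra $\cS_d$ contains a Haar tuple.
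\end{proposition}

\begin{proof}
Let $X=\sum_is_i\otimes s_i$. Its odd moments under $\id\otimes\tau$ vanish. For $t>0$ put
\[
b=b_t=(\id\otimes\tau)\big((t+\ii X)^{-1}\big)=(\id\otimes\tau)\big(t(t^2+X^2)^{-1}\big),\qquad\beta=\beta_t=\tau(b_t).
\]
The element $b$ is positive, invertible and smooth in $t$. It is invariant, because each $(\id\otimes\tau)(X^n)=\sum_\pi s(\xi_\pi)$ is. Taking the Schur complement for the decomposition $\cF=\C\Omega\oplus\bigoplus_i\cF\otimes e_i$ of the second leg gives the Dyson equation
\begin{equation}\label{eq:dyson}
b^{-1}=t+\Phi_s(b).
\end{equation}
Hence $z_i=b^{1/2}s_ib^{1/2}$ is a covariant tuple with $\sum_iz_i^2=1-tb$.

\emph{Step 1: $\|b_t\|\leq C\beta_t$.} Put $V=\sum_i\ell_i\otimes z_i$. Then $V^*V=1\otimes(1-tb)$, so $\|V\|<1$, and
\[
(1\otimes b^{1/2})(t+\ii X)(1\otimes b^{1/2})=1-V^*V+\ii V+\ii V^*=(1+\ii V^*)(1+\ii V).
\]
Invert this identity, expand in geometric series, and use $\ell_i^*\Omega=0$. The definition of $b$ gives $b\Omega=\beta\sum_n(-\ii)^nw_n$, where $w_n(I)=\tau(bz_I)/\beta$. Since $w_n\in\Fix_n$, Lemma \ref{lem:contraction} and \eqref{eq:bozejko} give
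\begin{equation}\label{eq:series}
\frac b\beta=\sum_{n\geq0}(-\ii)^nW(w_n),\qquad\|W(w_n)\|\leq(n+1)\rho^{n/2}.
\end{equation}
The bounds are summable and independent of $t$.

\emph{Step 2: $t\beta_t\to0$ along some sequence $t\to0$.} By \eqref{eq:dyson}, $\tau(b\Phi_s(b))=1-t\beta$, and
\[
\frac{\mathrm d}{\mathrm dt}\tau(\log b)=\tau(b^{-1}\dot b)=t\dot\beta+\frac12\frac{\mathrm d}{\mathrm dt}\tau(b\Phi_s(b))=\frac12(t\dot\beta-\beta).
\]
So $F(t)=\frac12t\beta-\tau(\log b)$ has derivative $\beta$. We also have $b^{-1}\geq s_1bs_1$. Monotonicity and multiplicativity of the Fuglede--Kadison determinant give $-\tau(\log b)\geq\tau(\log|s_1|)>-\infty$. Thus $F$ is bounded below, so $\int_0^1\beta_t\,\mathrm dt<\infty$, and the claim follows.

\emph{Step 3: convergence along this sequence.} By Steps 1 and 2, $\sum_iz_i^2\to1$ in norm. Hence $\langle\xi_\pi,w_n\rangle\to1$ for every $\pi$, that is, $w_n\to v_n$. By \eqref{eq:series}, $b_t/\beta_t$ converges in norm to
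\[
f=\sum_{m\geq0}(-1)^mW(v_{2m}).
\]
On $\cF$ we have $\Phi_s=\sum_i(\ell_i+\ell_i^*)(r_i+r_i^*)$. Its degree-preserving part is $d$ on $\Omega$, and is the sum of a cyclic rotation and its inverse in each positive degree. Since $h$ is a trace, $v_n$ is rotation invariant and $\sum_i\ell_i^*r_i^*v_{n+2}=v_n$. Therefore
\[
\tau(f\Phi_s(f))=d+2\sum_{m\geq1}\|v_{2m}\|^2-2\sum_{m\geq0}\|v_{2m}\|^2=d-2>0.
\]
As $\tau(b\Phi_s(b))=1-t\beta\to1$, it follows that $\beta_t\to(d-2)^{-1/2}$. So $z_i$ converges in norm to $x_i=(d-2)^{-1/2}f^{1/2}s_if^{1/2}$. This tuple is covariant and satisfies $\sum_ix_i^2=1$, so it is a Haar tuple by (C1).
\end{proof}

\subsection{A deformation of the free sphere}

Let $x$ be the generating tuple of $B$, and let $s$ be the semicircular tuple of $\tilde B=B*\cS_d$.

\begin{lemma}\label{lem:smooth}
There is a Banach $*$-algebra $\mathcal A$, continuously included in $\tilde B$ and containing the polynomials in $x$ and $s$, on which $1+\Phi_x$ is invertible. The inverse preserves self-adjoint invariant elements.
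\end{lemma}

\begin{proof}
Let $\mathcal P_n$ be the space of polynomials of degree at most $n$ in $x$ and $s$. We first extend Theorem \ref{thm:On}(c) to $\mathcal P_n$ by the usual Haagerup argument. Expand $y\in\mathcal P_n$ in Wick words \eqref{eq:wick}, taking the $b_j$ from an orthonormal basis of the polynomials in $x$ of degree at most $n$. The operators $V=b_0\ell_{i_1}\cdots b_{j-1}\ell_{i_j}$ of a given length are isometries with orthogonal ranges. So the terms with given $m$ and $j$ add up to an operator $\sum_{V,V'}Vb_{V,V'}V'^*$, where $b_{V,V'}\in B$ has degree at most $n$ and $\sum\|b_{V,V'}\|_2^2\leq\|y\|_2^2$. Its norm is at most $(\sum\|b_{V,V'}\|^2)^{1/2}$. There are at most $(n+1)^2$ pairs $(m,j)$. After increasing $p$, we obtain $\|y\|\leq C(1+n)^p\|y\|_2$ on $\mathcal P_n$.

Let $y_n$ denote the component of $y$ in $\mathcal E_n=\mathcal P_n\ominus\mathcal P_{n-1}$, and let $\mathcal A$ consist of those $y\in L^2(\tilde B)$ with
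\[
\|y\|_{\mathcal A}=\sum_n(1+n)^{p+1}\|y_n\|_2<\infty.
\]
Then $\mathcal A\subset\tilde B$ continuously, and the involution is isometric. If $y\in\mathcal E_k$, $z\in\mathcal E_l$ and $k\leq l$, then $yz$ has components only in degrees $l-k,\dots,l+k$. Hence
\[
\|yz\|_{\mathcal A}\leq(2k+1)^{1/2}(1+2l)^{p+1}C(1+k)^p\|y\|_2\|z\|_2\leq C'\|y\|_{\mathcal A}\|z\|_{\mathcal A}.
\]
So $\mathcal A$ is a Banach $*$-algebra for an equivalent norm.

By Theorem \ref{thm:gap} and \eqref{eq:coarse}, $\|\Phi_x\|\leq\omega$ on $L^2(\tilde B)\ominus\C1$. Moreover $\Phi_x^m$ changes degrees by at most $2m$. Thus $\|\Phi_x^my\|_{\mathcal A}\leq(4m+1)^{p+2}\omega^m\|y\|_{\mathcal A}$ whenever $\tau(y)=0$. The required inverse is $y\mapsto\frac12\tau(y)+\sum_{m\geq0}(-\Phi_x)^m(y-\tau(y))$.
\end{proof}

\begin{proposition}\label{prop:deformation}
For every $\epsilon>0$ there is a covariant Haar tuple $x'$ in $\tilde B$ such that $\sum_i\|x_i'-x_i\|\leq\epsilon/2$ and the operator $\Theta(y)=\sum_ix_i'yx_i$ on $L^2(\tilde B)$ has norm less than $1$.
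\end{proposition}

\begin{proof}
Consider the equation $\sum_i(a(x_i+ts_i)a)^2=1$, for real $t$ and for $a$ in the real Banach space of self-adjoint invariant elements of $\mathcal A$. The left side takes values in this space. The equation holds at $(t,a)=(0,1)$, where the derivative in $a$ is $2(1+\Phi_x)$. By Lemma \ref{lem:smooth} and the implicit function theorem, there is a smooth solution $a(t)$ near $t=0$ with $a(0)=1$. By (C1),
\[
x_i'=a(t)(x_i+ts_i)a(t)=x_i+t\big(s_i+\dot a(0)x_i+x_i\dot a(0)\big)+O(t^2)
\]
is a covariant Haar tuple.

The operator $\Theta$ is a self-adjoint contraction with $\|\Theta-\Phi_x\|=O(t)$. For small $t$, its spectrum consists of a simple eigenvalue near $1$, with an eigenvector $w=1+O(t)$, and a part within $O(t)$ of $[-\omega,\omega]$. Suppose that this eigenvalue equals $1$ along a sequence of nonzero $t\to0$. Then
\[
\sum_i\|x_i'w-wx_i\|_2^2=2\|w\|_2^2-2\langle w,\Theta w\rangle=0.
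\]
Dividing $x_i'w-wx_i=0$ by $t$ shows that $(s_i)_i$ lies in the closure of
\[
\{(x_iv+v'x_i)_i:v,v'\in L^2(\tilde B)\}.
\]
Let $\mathcal N$ be the von Neumann algebra of $(B\otimes B^{\op},\tau\otimes\tau)$. For each $j$, project onto the summand $L^2(B)\otimes e_j\otimes L^2(B)\cong L^2(\mathcal N)$ of \eqref{eq:fock}. We find that $(\delta_{ij}1)_i$ lies in the closure of the range of
\[
L^2(\mathcal N)^2\to L^2(\mathcal N)^d,\qquad(v,v')\mapsto\big((x_i\otimes1)v+(1\otimes x_i^{\op})v'\big)_i.
\]
This is a map of right $\mathcal N$-modules, so it has dense range. Comparing von Neumann dimensions gives $d\leq2$, a contradiction. Hence every sufficiently small $t\neq0$ works.
\end{proof}

\subsection{Removing the spectrum outside $[-\omega,\omega]$}

We measure the effect of the deformation using the zonal polynomials of the free sphere. They play the role of the non-backtracking walk polynomials of a regular graph. Define them by $Z_0=1$ and
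\[
tZ_k(t)=(1-c_{k-1}^2)Z_{k+1}(t)+c_{k-1}^2Z_{k-1}(t).
\]
Let $f_{k,1},\dots,f_{k,D_k}$ be noncommutative polynomials, with coefficient tensors in $H_k$, whose values at $x$ form an orthonormal basis of $x(H_k)$. Put $\mu(t)=\sqrt q$ for $0\leq t\leq\omega$. For $t>\omega$, let $\mu(t)$ be the larger root of $\mu^2-(1+q)t\mu+q=0$. Then $\mu$ is continuous, strictly increasing on $[\omega,\infty)$, and $\mu(1)=1$.

\begin{lemma}\label{lem:zonal}
\begin{enumerate}
\item[(a)] In the algebraic tensor product of $B$ and $B^{\op}$,
\[
Z_k(\Xi)=D_k^{-1}\sum_jf_{k,j}(x)\otimes(f_{k,j}(x)^*)^{\op}.
\]
\item[(b)] Let $\sigma\neq0$ be a finite positive measure on $[-1,1]$, and let $t_\sigma$ be the largest modulus of a point of its support. Then $\limsup_k|\int Z_k\,\mathrm d\sigma|^{1/k}\leq\mu(t_\sigma)$, with equality if $t_\sigma>\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Identify $a\otimes b^{\op}$ with the operator $y\mapsto a\tau(by)$ on $L^2(B)$. Left multiplication by $\Xi$ becomes $Y\mapsto\sum_ix_iYx_i$, and the sum in (a) becomes the projection $p_k$ onto $H_k$. By Lemma \ref{lem:sphere} and \eqref{eq:wenzl},
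\[
\sum_ix_ip_kx_i=c_k^2p_{k+1}+c_{k-1}^2q_k^{-1}p_{k-1},
\]
where the last term is absent for $k=0$. So $p_k/D_k$ satisfies the recursion that defines $Z_k$.

(b) By (a), the $Z_k$ are orthogonal polynomials for the law of $\Xi$. This law is symmetric with support $[-\omega,\omega]$, so $Z_k$ has the parity of $k$ and all its zeros lie in that interval. We have $c_k^2\to q/(1+q)$. The ratio asymptotics for orthogonal polynomials with convergent recursion coefficients \cite[Section 4.1]{Nev79} say that $Z_{k+1}(t)/Z_k(t)$ converges to the root of larger modulus of $\mu^2-(1+q)t\mu+q=0$, locally uniformly on $\C\setminus[-\omega,\omega]$. Hence $Z_k(t)^{1/k}\to\mu(t)$ for $t>\omega$. Since the zeros are real, $|Z_k(t)|\leq|Z_k(t+\ii\delta)|$ for real $t$ and $\delta$. Letting $\delta\to0$ gives $\limsup_k\max_{[-\omega,\omega]}|Z_k|^{1/k}\leq\sqrt q$.

Outside $[-\omega,\omega]$, $|Z_k(t)|$ increases with $|t|$, so the upper bound follows. If $\omega<t_0<t_\sigma$ and $k$ is even, then
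\[
\int Z_k\,\mathrm d\sigma\geq\sigma(\{|t|\geq t_0\})Z_k(t_0)-\sigma([-1,1])\max_{[-\omega,\omega]}|Z_k|.
\]
Letting $k\to\infty$ and then $t_0\to t_\sigma$ gives equality.
\end{proof}

\begin{theorem}\label{thm:model}
For every $\epsilon>0$ there are $N$ and a Haar tuple $x$ in $\cS_N$ with $\Lambda(x)\leq\omega+\epsilon$.
\end{theorem}

\begin{proof}
Fix $x'$ in $\tilde B$ and $\Theta$ as in Proposition \ref{prop:deformation}, and put $\gamma=\mu(\|\Theta\|)<1$. Let $E_B:\tilde B\to B$ be the trace-preserving conditional expectation. By (C2), $E_B(f_{k,j}(x'))=\gamma_kf_{k,j}(x)$ for a scalar $\gamma_k$. Lemma \ref{lem:zonal} gives
\[
\gamma_k=\langle1,Z_k(\Theta)1\rangle\in\mathbb R,\qquad\limsup_k|\gamma_k|^{1/k}\leq\gamma.
\]

Now let $x$ be any Haar tuple in $\cS_N$. The inclusion $B\subset\cS_N$ extends to an inclusion $\tilde B\subset\cS_N*\cS_d=\cS_{N+d}$, which makes $x'$ a Haar tuple in $\cS_{N+d}$. We claim that
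\begin{equation}\label{eq:improve}
\mu(\Lambda(x'))\leq\max\{\gamma^2\mu(\Lambda(x)),\ \mu(\omega+\epsilon)\}.
\end{equation}
The number $\gamma$ depends only on the deformation fixed above, and not on the inclusion $B\subset\cS_N$. So the theorem follows by starting from Proposition \ref{prop:scaling} and applying \eqref{eq:improve} finitely many times.

Let $\mathcal K=L^2(\cS_N)\ominus L^2(B)$. For $y\in\mathcal K$ and $v,w\in\tilde B$ we have
\begin{equation}\label{eq:amalgam}
\langle y,vyw\rangle=\langle y,E_B(v)yE_B(w)\rangle.
\end{equation}
To see this, take $v$ and $w$ to be Wick words over $B$, not both of length zero, and compare $yw^*$ with $vy$ in \eqref{eq:fock}. If the lengths differ, these vectors lie in different summands. If the lengths agree, the first leg of $yw^*$ lies in $\mathcal K$ and that of $vy$ lies in $L^2(B)$. In both cases $\langle yw^*,vy\rangle=0$, which proves \eqref{eq:amalgam}.

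By \eqref{eq:amalgam} and Lemma \ref{lem:zonal}(a),
\[
\langle y,Z_k(\Phi_{x'})y\rangle=\gamma_k^2\langle y,Z_k(\Phi_x)y\rangle\qquad(y\in\mathcal K).
\]
Let $\sigma$ be the spectral measure of $\Phi_{x'}$ at a nonzero $y\in\mathcal K$. By Lemma \ref{lem:zonal}(b), either $t_\sigma\leq\omega$ or $\mu(t_\sigma)\leq\gamma^2\mu(\Lambda(x))$. So the bound \eqref{eq:improve} holds for the restriction of $\Phi_{x'}$ to the closed invariant subspace $\mathcal K'$ generated by $\mathcal K$.

The orthogonal complement of $\C1\oplus\mathcal K'$ is also invariant under $\Phi_{x'}$. It is contained in
\[
(L^2(B)\ominus\C1)\oplus(L^2(\cS_{N+d})\ominus L^2(\cS_N)),
\]
where $\|\Phi_x\|\leq\omega$ by Theorem \ref{thm:gap} and \eqref{eq:coarse}. Since $\|\Phi_{x'}-\Phi_x\|\leq\epsilon$, the norm of $\Phi_{x'}$ on this complement is at most $\omega+\epsilon$. This proves \eqref{eq:improve}.
\end{proof}

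\section{Quantum expanders from the free sphere}\label{sec:matrices}

\subsection{Left and right multiplication by Gaussian matrices}

Let $G_1,\dots,G_N$ be independent $n\times n$ GUE matrices with entries of variance $1/n$. Let $P$ be a noncommutative polynomial in self-adjoint variables $\mathsf L_1,\dots,\mathsf L_N,\mathsf R_1,\dots,\mathsf R_N,\mathsf E$. We evaluate it in three ways.
\begin{itemize}
\item $P_{(n)}$ acts on $\M_n$, with $\mathsf L_iY=G_iY$, $\mathsf R_iY=YG_i$ and $\mathsf E=\Pi$.
\item $P_{\mathrm I}$ acts on $\cF\otimes\cF$, with $\mathsf L_i=(\ell_i+\ell_i^*)\otimes1$, $\mathsf R_i=1\otimes(r_i+r_i^*)$ and $\mathsf E=0$.
\item $P_{\mathrm{II}}$ acts on $\cF$, with $\mathsf L_i=\ell_i+\ell_i^*$, $\mathsf R_i=r_i+r_i^*$ and $\mathsf E$ the projection onto $\C\Omega$.
\end{itemize}
The next proof rests on the Wiener chaos decomposition and on the approximate orthogonality of permutation operators, for which see \cite{Har24}.

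\begin{theorem}\label{thm:two-sided}
Almost surely, $\limsup_n\|P_{(n)}\|\leq\max\{\|P_{\mathrm I}\|,\|P_{\mathrm{II}}\|\}$.
\end{theorem}

\begin{proof}
Let $\mathcal H_n$ be the Hilbert space of functions $F$ of $G_1,\dots,G_N$, with values in the operators on $\M_n$, under the norm $(\mathbb E\|F\|_{\mathrm{HS}}^2)^{1/2}$. It is graded by Wiener chaos. The variables $\mathsf L_i,\mathsf R_i,\mathsf E$ act on its polynomial elements by composition on the left, as symmetric operators. They preserve the subspace of functions that are equivariant under simultaneous unitary conjugation.

\emph{Step 1: diagrams.} For a permutation $\sigma\in\mathfrak S_{k+2}$, let $\Tr_\sigma(A_1,\dots,A_{k+2})$ be the product, over the cycles of $\sigma$, of the traces $\Tr(A_jA_{\sigma(j)}\cdots)$. For $\mathbf i\in[N]^k$, let $F_{\sigma,\mathbf i}$ be the projection onto the $k$th chaos of the function $F$ defined by
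\[
\Tr(Y'F(Y))=n^{-1}\Tr_\sigma(G_{i_1},\dots,G_{i_k},Y,Y').
\]
By Schur--Weyl duality, these elements span the equivariant part of the $k$th chaos. The element $F_{\sigma,\mathbf i}$ depends only on the orbit of $(\sigma,\mathbf i)$ under relabelling of the first $k$ points. We call such an orbit a \emph{diagram} of degree $k$.

A diagram has type I if $k+1$ and $k+2$ lie in the same cycle, and type II otherwise. It is specified by its type, two possibly empty words $I$ and $J$, and a multiset $\mathcal C$ of nonempty cyclic words. The corresponding function is
\[
\text{(I)}\quad F(Y)=\frac1nG_IYG_J\prod_{C\in\mathcal C}\Tr G_C,\qquad\text{(II)}\quad F(Y)=\frac1nG_I\Tr(G_JY)\prod_{C\in\mathcal C}\Tr G_C.
\]
Let $\mathcal V_k$ be the vector space with the diagrams of degree $k$ as a basis. It does not depend on $n$.

\emph{Step 2: inner products.} In the inner product of two elements of the $k$th chaos, only the Wick pairings that join one factor to the other contribute. Thus $\mathcal H_n$ induces on $\mathcal V_k$ the form
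\[
\langle(\sigma,\mathbf i),(\sigma',\mathbf i')\rangle_n=\sum_{\pi\in\mathfrak S_k:\ \mathbf i'\circ\pi^{-1}=\mathbf i}\Gamma(\sigma,\pi\sigma'\pi^{-1}),\qquad\Gamma(\sigma,\sigma')=n^{\#(\sigma^{-1}\sigma')-k-2},
\]
where $\#$ counts cycles. Define $\langle\cdot,\cdot\rangle_\infty$ by replacing $\Gamma$ with the identity matrix, and declare different degrees orthogonal. The map $(\sigma,\mathbf i)\mapsto(k!)^{-1/2}\sum_\pi\delta_{\pi\cdot(\sigma,\mathbf i)}$ embeds $\mathcal V_k$ in $\ell^2(\mathfrak S_{k+2}\times[N]^k)$. Under this embedding, the two forms are the restrictions of those given by $\Gamma\otimes1$ and by $1$.

The matrix $\Gamma$ is symmetric and nonnegative, with unit diagonal and row sums $\prod_{j=1}^{k+1}(1+j/n)$. So $\|\Gamma-1\|\leq e^{(k+2)^2/n}-1$. It follows that on $\mathcal V_{\leq k}=\bigoplus_{j\leq k}\mathcal V_j$,
\begin{equation}\label{eq:gram}
\langle v,w\rangle_n=\langle v,\Gamma_nw\rangle_\infty,\qquad\|\Gamma_n-1\|\leq\delta:=e^{(k+2)^2/n}-1,
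\end{equation}
for some self-adjoint operator $\Gamma_n$. Here and below, operator norms on $\mathcal V_{\leq k}$ refer to $\langle\cdot,\cdot\rangle_\infty$. We assume that $\delta\leq\frac12$, so that $\mathcal V_{\leq k}$ embeds in $\mathcal H_n$.

For $\langle\cdot,\cdot\rangle_\infty$, distinct diagrams are orthogonal, and the squared norm of a diagram is the order of its stabiliser in $\mathfrak S_k$. A stabilising permutation fixes the cycles through $k+1$ and $k+2$ pointwise, so this order depends only on $\mathcal C$. The completion of $\bigoplus_k\mathcal V_k$ is therefore a direct sum of copies of $\cF\otimes\cF$, one for each type and each $\mathcal C$. The words $I$ and $J$ index the bases of the two factors.

\emph{Step 3: operators.} The operators $\mathsf L_i$ and $\mathsf R_i$ change the chaos degree by $\pm1$. Their raising parts act on diagrams independently of $n$. For $\mathsf L_i$ the action is $I\mapsto iI$. For $\mathsf R_i$ it is $J\mapsto Ji$ in type I and $I\mapsto Ii$ in type II. Let $A$ be one of these raising parts, truncated to $\mathcal V_{\leq k}$, so that $\|A\|\leq1$. By symmetry, the lowering part is the adjoint of $A$ for $\langle\cdot,\cdot\rangle_n$. By \eqref{eq:gram} this is $\Gamma_n^{-1}A^*\Gamma_n=A^*+O(\delta)$, where $A^*$ is the adjoint for $\langle\cdot,\cdot\rangle_\infty$.

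The operator $\mathsf E$ fixes the diagrams of type II with $I$ empty, and sends every diagram to a multiple of one of these. So it is the $\langle\cdot,\cdot\rangle_n$-orthogonal projection onto their span. By \eqref{eq:gram}, it is within $O(\delta)$ of the $\langle\cdot,\cdot\rangle_\infty$-orthogonal projection onto the same span.

Hence each variable, compressed to $\mathcal V_{\leq k}$, is within $O(\delta)$ of the compression of an operator that does not depend on $n$. The implied constants are absolute. Evaluating $P$ at these limit operators gives $P_{\mathrm I}$ on each summand of type I and $P_{\mathrm{II}}\otimes1$ on each summand of type II. Let $M=\max\{\|P_{\mathrm I}\|,\|P_{\mathrm{II}}\|\}$ and $l=\deg P$. The compression has no effect when $P$ is applied to a vector of degree at most $k-l$. Therefore
\begin{equation}\label{eq:onestep}
\|P_{(n)}v\|_\infty\leq(M+C_P\delta)\|v\|_\infty\qquad(v\in\mathcal V_{\leq k-l}),
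\end{equation}
where $\|\cdot\|_\infty$ is the norm of $\langle\cdot,\cdot\rangle_\infty$ and $C_P$ depends only on $P$.

\emph{Step 4: moments.} Replacing $P$ by $P^*P$, we may assume that it is self-adjoint. Take $m=\lfloor n^{1/4}\rfloor$ and $k=ml$, so that $\delta\to0$. The empty diagram of type I is the unit vector $n^{-1}\id$. Applying \eqref{eq:onestep} to it $m$ times gives
\[
\mathbb E\|P_{(n)}\|^{2m}\leq\mathbb E\|P_{(n)}^m\|_{\mathrm{HS}}^2\leq2n^2(M+C_P\delta)^{2m}.
\]
Markov's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\subsection{Correcting the Kraus operators}

We need to restore the relation $\sum_iK_i^2=1$ without adding Kraus operators. Kwok, Lau and Ramachandran \cite{KLR21} do this by operator scaling, with a logarithmic loss in the dimension. Allowing additive corrections avoids that loss. We use Ricard's theorem \cite{Ric15} that the Mazur map $\mathsf M(Y)=\operatorname{sgn}(Y)|Y|^{1/2}$ satisfies
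\begin{equation}\label{eq:mazur}
\|\mathsf M(Y)-\mathsf M(Y')\|_2^2\leq C_0\|Y-Y'\|_1
\end{equation}
for self-adjoint matrices of any size. Here the norms are Schatten norms and $C_0$ is absolute. Write $\{K,Y\}=KY+YK$.

\begin{lemma}\label{lem:correction}
There are $\delta_0,C>0$, depending only on $d$, with the following property. Let $K$ be a tuple in $\M_n$ with $\|\sum_iK_i^2-1\|\leq\delta\leq\delta_0$ and $\|\Phi_K-\Pi\|\leq0.95$. Then there is a tuple $K'$ in $\M_n$ with $\sum_iK_i'^2=1$ and $\max_i\|K_i'-K_i\|\leq2C\delta$.
\end{lemma}

\begin{proof}
Assume that $\delta_0\leq0.01$. Let $Y=Y^*$ and $Z=\mathsf M(Y)$. Then
\[
\sum_i\|\{K_i,Z\}\|_2^2=2\Tr\Big(Z^2\sum_iK_i^2\Big)+2\langle Z,\Phi_K(Z)\rangle\geq0.08\|Z\|_2^2=0.08\|Y\|_1.
\]
Fix $i$, and put
\[
\tilde K=\begin{pmatrix}0&K_i\\K_i&0\end{pmatrix},\qquad\tilde Y=\begin{pmatrix}Y&0\\0&-Y\end{pmatrix},\qquad U=(\tilde K-\ii)(\tilde K+\ii)^{-1}.
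\]
For any matrix $X$ we have $[U,X]=2\ii(\tilde K+\ii)^{-1}[\tilde K,X](\tilde K+\ii)^{-1}$. Since $\|\tilde K\|\leq2$, the Schatten norms of $[U,X]$ and $[\tilde K,X]$ agree up to absolute constants. Applying \eqref{eq:mazur} to $\tilde Y$ and $U\tilde YU^*$ therefore gives $\|\{K_i,Z\}\|_2^2\leq C_1\|\{K_i,Y\}\|_1$. Hence $\|Y\|_1\leq C\sum_i\|\{K_i,Y\}\|_1$. By duality, every self-adjoint $X$ can be written as
\begin{equation}\label{eq:solve}
X=\sum_i\{K_i,A_i\},\qquad A_i=A_i^*,\qquad\max_i\|A_i\|\leq C\|X\|.
\end{equation}

Start from $K^{(0)}=K$. Given $K^{(m)}$, solve \eqref{eq:solve} for $X_m=1-\sum_i(K_i^{(m)})^2$, always with the original $K$, and put $K_i^{(m+1)}=K_i^{(m)}+A_i$. Then
\[
X_{m+1}=-\sum_i\big(\{K_i^{(m)}-K_i,A_i\}+A_i^2\big).
\]
If $\|X_j\|\leq2^{-j}\delta$ for $j\leq m$, then $\|K_i^{(m)}-K_i\|\leq2C\delta$, and so $\|X_{m+1}\|\leq5dC^2\delta\|X_m\|$. For $\delta_0\leq(10dC^2)^{-1}$ the induction continues, and $K^{(m)}$ converges to the required tuple.
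\end{proof}

\subsection{The optimal expanders}

\begin{theorem}\label{thm:upper}
Let $\epsilon>0$. For every sufficiently large $n$ there is a tuple $K'$ in $\M_n$ such that $\Phi_{K'}$ is an undirected bistochastic map of degree $d$ with $\lambda(\Phi_{K'})\leq\omega+3\epsilon$. This map is an extreme point of the set of channels, and is not mixed unitary.
\end{theorem}

\begin{proof}
We may assume that $\epsilon\leq0.01$. Take $x$ in $\cS_N$ from Theorem \ref{thm:model}, and let $0<\delta\leq\delta_0$. Choose self-adjoint polynomials $p_i$ with $p_i(s)$ close to $x_i$ in norm, and put $K_i=p_i(G_1,\dots,G_N)$.

The operator $\Phi_K-\Pi$ has the form $P_{(n)}$. As $p_i(s)\to x_i$, we have $\|P_{\mathrm I}\|\to\|\Xi\|=\omega$ and $\|P_{\mathrm{II}}\|\to\Lambda(x)\leq\omega+\epsilon$. Theorem \ref{thm:two-sided} also applies to left multiplication by $\sum_iK_i^2-1$. So we can fix the $p_i$, with $\|p_i(s)-x_i\|\leq\delta$, such that almost surely
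\[
\|\Phi_K-\Pi\|\leq\omega+2\epsilon,\qquad\Big\|\sum_iK_i^2-1\Big\|\leq\delta
\]
for all large $n$. Let $K'$ be given by Lemma \ref{lem:correction}. The map $\Phi_{K'}$ is undirected and bistochastic, and $\|\Phi_{K'}-\Phi_K\|=O(\delta)$. For small $\delta$ we obtain $\lambda(\Phi_{K'})\leq\omega+3\epsilon$.

By Lemma \ref{lem:sphere}, the $d^2$ products $x_ix_j$ are linearly independent. By the almost sure asymptotic freeness of GUE matrices \cite{Voi91,HT05}, the Gram matrix of the $K_i'K_j'$ with respect to $\tr$ is eventually within $O(\delta)$ of that of the $x_ix_j$. So for small $\delta$ and large $n$, the $K_i'K_j'$ are linearly independent. Hence the degree is exactly $d$, and $\Phi_{K'}$ is an extreme channel by Choi's criterion \cite{Cho75}. An extreme channel of degree greater than one is not mixed unitary.
\end{proof}

Letting $\epsilon$ tend to zero slowly with $n$, and using Theorem \ref{thm:lower} and \eqref{eq:cheeger}, we obtain Theorem A. The strict inequality in its statement is equivalent to $d^2<(d-1)(d+2)$, which holds for $d\geq3$.

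\section{The expansion constant for property (T) quantum groups}\label{sec:T}

We use the notation of \cite{BCV25}. Let $\hat\G$ be an infinite discrete quantum group with property (T). Let $E=\bar E\subset\mathrm{Irred}(\G)$ be finite, with central projection $p_E\in\ell^\infty(\hat\G)$, and put $M_E=\bigoplus_{x\in E}B(\mathcal H_x)$. By definition \cite{Fim10}, $(E,\epsilon)$ is a Kazhdan pair if the following holds. For every unitary representation $V$ without nonzero invariant vectors and every unit vector $\xi$ in its space, there are $x\in E$ and a unit vector $\eta\in\mathcal H_x$ with
\[
\|V^x(\eta\otimes\xi)-\eta\otimes\xi\|\geq\epsilon.
\]
Since $\hat\G$ is unimodular \cite{Fim10}, its antipode $\hat S$ restricts to an involutive $*$-anti-automorphism of $M_E$. A state $\psi$ on $M_E$ is \emph{symmetric} if $\psi\circ\hat S=\psi$.

The bound \eqref{eq:BCV} is obtained from the normalised trace on $\bigoplus_{x\in E}\mathcal H_x$. For groups, Pak and \.Zuk \cite{PZ02} removed the dependence on the size of the generating set when automorphisms permute it transitively. A minimax argument gives a suitable state without any such symmetry.

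\begin{proposition}\label{prop:minimax}
The pair $(E,\epsilon)$ is a Kazhdan pair if and only if there is a symmetric state $\psi$ on $M_E$ such that $(\psi\otimes\id)(V)\leq1-\epsilon^2/2$ for every unitary representation $V$ without nonzero invariant vectors.
\end{proposition}

\begin{proof}
Let $\mathcal D\subset M_E$ be the set of elements $p_E\re(\id\otimes\varphi_\xi)(V)$, where $V$ has no nonzero invariant vectors and $\varphi_\xi$ is a vector state. This set is bounded, and taking direct sums shows that it is convex. We have
\[
\|V^x(\eta\otimes\xi)-\eta\otimes\xi\|^2=2-2\re\langle\eta\otimes\xi,V^x(\eta\otimes\xi)\rangle.
\]
So $(E,\epsilon)$ is a Kazhdan pair exactly when every $a\in\mathcal D$ has least eigenvalue at most $1-\epsilon^2/2$. The least eigenvalue is $\min_\psi\psi(a)$, taken over the states of $M_E$. By the minimax theorem,
\[
\sup_{a\in\mathcal D}\min_\psi\psi(a)=\min_\psi\sup_{a\in\mathcal D}\psi(a).
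\]
The condition is therefore equivalent to the existence of a single state $\psi_0$ with $\re(\psi_0\otimes\id)(V)\leq1-\epsilon^2/2$ for all such $V$. Finally, $(\hat S\otimes\id)(V)=V^*$, so the symmetric state $\psi=\frac12(\psi_0+\psi_0\circ\hat S)$ satisfies $(\psi\otimes\id)(V)=\re(\psi_0\otimes\id)(V)$.
\end{proof}

\begin{theorem}\label{thm:T}
Let $(E,\epsilon)$ be a symmetric Kazhdan pair, and let $\psi$ be as in Proposition \ref{prop:minimax}. For every irreducible unitary representation $U$ of $\hat\G$ on $\C^n$, $n\geq2$, the map $\Psi_{\psi,U}(Y)=(\psi\otimes\id)(U(1\otimes Y)U^*)$ is undirected and bistochastic, has degree at most $\sum_{x\in E}(\dim x)^2$, and satisfies
\[
\lambda_2(\Psi_{\psi,U})\leq1-\frac{\epsilon^2}2,\qquad h_Q(\Psi_{\psi,U})\geq\frac{\epsilon^2}4.
\]
\end{theorem}

\begin{proof}
We follow the reduction in \cite[Sections 2.4 and 3]{BCV25}. The map is bistochastic by unimodularity. Its Kraus operators lie in the span of the matrix entries of the $U^x$, $x\in E$, which gives the bound on the degree. As an operator on $\M_n\cong\C^n\otimes\overline{\C^n}$, it equals $(\psi\otimes\id)(U\otimes\bar U)$, which is self-adjoint because $\psi$ is symmetric. The invariant vectors of $U\otimes\bar U$ are the intertwiners of $U$, hence the scalars. Apply Proposition \ref{prop:minimax} to their orthogonal complement, and then use \eqref{eq:cheeger}.
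\end{proof}

By the converse direction of Proposition \ref{prop:minimax}, if $\epsilon$ is the best Kazhdan constant for $E$, then no symmetric state supported on $E$ has a gap larger than $\epsilon^2/2$ in all representations without invariant vectors.

\section{Discussion}\label{sec:discussion}

\subsection{Explicit constructions}

Theorem \ref{thm:upper} is probabilistic and gives no rate of convergence. We do not know an explicit family attaining $2/\sqrt{d+2}$, nor whether $\lambda(\Phi)\leq2/\sqrt{d+2}$ can hold exactly in arbitrarily large dimensions. The optimality in Theorem A concerns the spectral gap. We make no claim that the resulting bound on $h_Q$ is optimal.

\subsection{Representations of the whole quantum group}

Let $U$ be a finite-dimensional representation of the dual of $O_d^+$, and let $\psi$ be the vector state at $e_1$ on the fundamental representation. The Kraus operators of $\Psi_{\psi,U}$ are then the images of one row of $(u_{ij})$. Our tuples satisfy the relation of such a row, but we do not know whether they extend to representations of the whole quantum group. It remains open whether the optimum is attained by channels of the form $\Psi_{\psi,U}$, and in particular whether it is attained in the presence of property (T).

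\begin{thebibliography}{IJJS26}
\small

\bibitem[Ban96]{Ban96} T. Banica, Th\'eorie des repr\'esentations du groupe quantique compact libre $O(n)$, \emph{C. R. Acad. Sci. Paris} 322 (1996).

\bibitem[BC07]{BC07} T. Banica and B. Collins, Integration over compact quantum groups, \emph{Publ. Res. Inst. Math. Sci.} 43 (2007).

\bibitem[BCZ09]{BCZ09} T. Banica, B. Collins and P. Zinn-Justin, Spectral analysis of the free orthogonal matrix, \emph{Int. Math. Res. Not.} (2009).

\bibitem[BG10]{BG10} T. Banica and D. Goswami, Quantum isometries and noncommutative spheres, \emph{Comm. Math. Phys.} 298 (2010).

\bibitem[BS98]{BS98} P. Biane and R. Speicher, Stochastic calculus with respect to free Brownian motion and analysis on Wigner space, \emph{Probab. Theory Related Fields} 112 (1998).

\bibitem[BoC24]{BoC24} C. Bordenave and B. Collins, Strong asymptotic freeness for independent uniform variables on compact groups associated to nontrivial representations, \emph{Invent. Math.} 237 (2024).

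\bibitem[BCV25]{BCV25} M. Brannan, E. Culf and M. Vernooij, Quantum expanders and property (T) discrete quantum groups, arXiv:2502.01974.

\bibitem[Cho75]{Cho75} M.-D. Choi, Completely positive linear maps on complex matrices, \emph{Linear Algebra Appl.} 10 (1975).

\bibitem[Cur10]{Cur10} S. Curran, Quantum rotatability, \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem[Fim10]{Fim10} P. Fima, Kazhdan's property T for discrete quantum groups, \emph{Internat. J. Math.} 21 (2010).

\bibitem[GJN18]{GJN18} C. E. Gonz\'alez-Guill\'en, M. Junge and I. Nechita, On the spectral gap of random quantum channels, arXiv:1811.08847.

\bibitem[Gur04]{Gur04} L. Gurvits, Classical complexity and quantum entanglement, \emph{J. Comput. System Sci.} 69 (2004).

\bibitem[HT05]{HT05} U. Haagerup and S. Thorbj{\o}rnsen, A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group, \emph{Ann. of Math.} 162 (2005).

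\bibitem[HN24]{HN24} E. Habbestad and S. Neshveyev, Subproduct systems with quantum group symmetry, \emph{J. Noncommut. Geom.} 18 (2024).

\bibitem[Har08]{Har08} A. W. Harrow, Quantum expanders from any classical Cayley graph expander, \emph{Quantum Inf. Comput.} 8 (2008).

\bibitem[Har24]{Har24} A. W. Harrow, Approximate orthogonality of permutation operators, with application to quantum information, \emph{Lett. Math. Phys.} 114 (2024).

\bibitem[Has07]{Has07} M. B. Hastings, Random unitaries give quantum expanders, \emph{Phys. Rev. A} 76 (2007).

\bibitem[HJK26]{HJK26} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, Questions on the structure of random embeddings of $L(\mathbb F_2)$, arXiv:2606.02985.

\bibitem[HRS07]{HRS07} J. W. Helton, R. Rashidi Far and R. Speicher, Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints, \emph{Int. Math. Res. Not.} (2007).

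\bibitem[IJJS26]{IJJS26} V. Iyer, S. Jain, S. Jordan and R. Somma, Efficient quantum circuits for high-dimensional representations of $SU(n)$ and Ramanujan quantum expanders, arXiv:2602.15180.

\bibitem[Jai26]{Jai26} S. Jain, Ramanujan quantum expanders from the Weil representation, arXiv:2609.38075.

\bibitem[JR06]{JR06} V. F. R. Jones and S. A. Reznikoff, Hilbert space representations of the annular Temperley--Lieb algebra, \emph{Pacific J. Math.} 228 (2006).

\bibitem[KLR21]{KLR21} T. C. Kwok, L. C. Lau and A. Ramachandran, Spectral analysis of matrix scaling and operator scaling, \emph{SIAM J. Comput.} 50 (2021).

\bibitem[LY23]{LY23} C. Lancien and P. Youssef, A note on quantum expanders, arXiv:2302.07772.

\bibitem[MS24]{MS24} T. Mai and R. Speicher, Fuglede--Kadison determinants of matrix-valued semicircular elements, preprint (2024).

\bibitem[Nev79]{Nev79} P. Nevai, \emph{Orthogonal polynomials}, Mem. Amer. Math. Soc. 213 (1979).

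\bibitem[P\.Z02]{PZ02} I. Pak and A. \.Zuk, On Kazhdan constants and mixing of random walks, \emph{Int. Math. Res. Not.} (2002).

\bibitem[Pis97]{Pis97} G. Pisier, Quadratic forms in unitary operators, \emph{Linear Algebra Appl.} 267 (1997).

\bibitem[Ric15]{Ric15} \'E. Ricard, H\"older estimates for the noncommutative Mazur maps, \emph{Arch. Math.} 104 (2015).

\bibitem[Shl99]{Shl99} D. Shlyakhtenko, $A$-valued semicircular systems, \emph{J. Funct. Anal.} 166 (1999).

\bibitem[Tim24]{Tim24} S. Timhadjelt, Non-Hermitian expander obtained with Haar distributed unitaries, arXiv:2406.10029.

\bibitem[Ver07]{Ver07} R. Vergnioux, The property of rapid decay for discrete quantum groups, \emph{J. Operator Theory} 57 (2007).

\bibitem[Voi91]{Voi91} D. Voiculescu, Limit laws for random matrices and free products, \emph{Invent. Math.} 104 (1991).

\bibitem[Wan95]{Wan95} S. Wang, Free products of compact quantum groups, \emph{Comm. Math. Phys.} 167 (1995).

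\bibitem[Wen87]{Wen87} H. Wenzl, On sequences of projections, \emph{C. R. Math. Rep. Acad. Sci. Canada} 9 (1987).

\end{thebibliography}

\end{document}
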